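\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\bH{\mathbb{H}}
\def\bS{\mathbb{S}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bN{\mathbb{N}}
\def\bF{\mathbb{F}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}
\def\ffi{\varphi}
\def\<{\langle}
\def\>{\rangle}
\def\tr{\mathrm{tr}}
\def\dist{\mathrm{dist}}
\def\Cov{\mathrm{Cov}}
\def\Ufin{\mathcal{U}_{\mathrm{fin}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\im}{Im}
\newcommand{\sn}[1]{[\![#1]\!]}

\begin{document}

\title[Factors of closed hyperbolic $3$-manifolds]
{Free entropy and the factors of closed hyperbolic $3$-manifolds}
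\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group factor of a closed hyperbolic $3$-manifold has trivial
fundamental group, and that the finite covers of any one such manifold give infinitely
many non-isomorphic factors (Theorem \ref{T-4.1}). Both facts come from a lower bound for
the $1$-bounded entropy, linear in the degree of the cover. It is obtained by applying a
transportation cost inequality to a flat connection built by free stochastic calculus.
The same connection shows that the Bernoulli actions of these groups are not
$\Ufin$-cocycle superrigid, although their first $\ell^2$-Betti numbers vanish.
\end{abstract}

\maketitle

\section*{Introduction}

Two basic problems about the II$_1$ factor $L\Gamma$ of a lattice $\Gamma$ in a simple Lie
group are whether it depends on the lattice, and what its fundamental group
$\{t>0:(L\Gamma)^t\cong L\Gamma\}$ is. The torsion-free non-uniform lattices in
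$\mathrm{PSL}_2(\bR)$ are free groups, and according to the recent preprint \cite{OA}
their factors are all isomorphic and have fundamental group $\bR_{>0}$. Here we consider
the next case, where $\Gamma$ is the fundamental group of a closed hyperbolic
$3$-manifold. Ozawa and Popa \cite{OP} proved that $L\Gamma$ is strongly solid, so it has no
Cartan subalgebra and the method by which Popa \cite{P1} found the first factors with
trivial fundamental group does not apply. Shlyakhtenko \cite{S2} proved that $L\Gamma$ is
strongly $1$-bounded in the sense of Jung \cite{Ju}, that is, Hayes' $1$-bounded entropy
$h(L\Gamma)$ \cite{Ha} is finite. This separates $L\Gamma$ from the free group factors. To
our knowledge, however, no two of these factors had been distinguished from each other,
and the fundamental group was not known for any of them.

We settle both problems. We show that $h(L\Lambda)\ge c\,[\Gamma:\Lambda]$ for all finite
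index subgroups $\Lambda$ of $\Gamma$, with $c=c(\Gamma)>0$. Hence each factor occurs for
only finitely many $\Lambda$, and the amplification formula of Hayes, Jekel and
Kunnawalkam Elayavalli \cite{HJK} shows that the fundamental group of $L\Gamma$ is trivial.
We do not compute $h(L\Gamma)$, and we leave open whether $L\Gamma$ determines the volume.

Our construction also bears on cocycle superrigidity. Popa \cite{P2,P3} proved that
Bernoulli actions of Kazhdan groups and of non-amenable products of infinite groups are
$\Ufin$-cocycle superrigid. Peterson and Sinclair \cite{PS} showed that this property
forces the first $\ell^2$-Betti number to vanish, and the converse has been conjectured
for non-amenable groups (see \cite{PS,Io}). We show that every closed hyperbolic
$3$-manifold group is a counterexample.

The entropy bound follows the idea with which Hiai and Ueda \cite[\S5]{HU} proved that
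projections of zero free entropy are free. One conditions a random matrix model on a set
of microstates, and a transportation cost inequality bounds the distance from the free
model by the logarithm of the probability of that set (see also \cite{BV}). We use this in
the opposite direction, to show that each small neighborhood of a unitary orbit is
exponentially unlikely. Concentration of measure was combined with $h$ in a related way in
\cite{HJNS}. The difficulty is to find a random matrix model of $\Gamma$ with enough
randomness. Shlyakhtenko \cite{S1} and Dabrowski and Ioana \cite{DI} obtained deformations
by solving free stochastic differential equations attached to suitable $\ell^2$-cocycles,
but all $\ell^2$-cocycles of our groups are inner. We start instead from a cocycle in a
representation that is only weakly contained in the regular one, a feature of these groups
already used in \cite{OP}. The resulting deformation violates the relations of $\Gamma$,
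and we cancel the error by the It\^o term of the noise. Removing an error by the quadratic
effect of an oscillation is an idea of Nash \cite{Na}. It works here because the
Dirichlet integral on the $2$-sphere is conformally invariant.

We fix definitions in \S1 and prove four geometric lemmas in \S2. In \S3 we construct the
flat connection on which everything rests. The main theorem is stated in \S4, and its
proof is completed in \S5 by means of the transportation cost inequality. Bernoulli
actions are treated in \S6.

\section{Definitions}

Let $(\cM,\tau)$ be a diffuse tracial von Neumann algebra generated by a finite tuple of
self-adjoint contractions. Unitary generators are understood through their real and
imaginary parts. For a weak* neighborhood $\cO$ of the distribution of the tuple, an
$\cO$-{\it microstate} is a tuple of self-adjoint $N\times N$ matrices of norm at most $2$
whose distribution under the normalized trace $\tr$ lies in $\cO$. Let $\Cov_\eps(\cO,N)$
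be the least number of unitary conjugation orbits whose $\eps$-neighborhoods in
$\|\cdot\|_2$ cover the $\cO$-microstates. The $1$-{\it bounded entropy} is
$$
h(\cM):=\sup_{\eps>0}\inf_{\cO}\limsup_{N\to\infty}\frac1{N^2}\log\Cov_\eps(\cO,N).
$$
We use the following known facts.

\begin{prop}\label{P-1.1}\
\begin{itemize}
\item[(i)] {\rm(\cite{Ha})} $h(\cM)$ does not depend on the generating tuple.
\item[(ii)] {\rm(\cite{HJK})} $h(\cM^t)=t^{-2}h(\cM)$ for a {\rm II}$_1$ factor $\cM$ and
$t>0$.
\item[(iii)] {\rm(\cite{S2}, \cite[Proposition A.16]{Ha})} If $\Lambda$ is a finitely
presented sofic group with an element of infinite order and $\beta_1^{(2)}(\Lambda)=0$,
then $h(L\Lambda)<\infty$.
\end{itemize}
\end{prop}

From now on $\bH$ is hyperbolic $3$-space, $\bS$ is its sphere at infinity, and $\Gamma$ is
a torsion-free cocompact discrete group of isometries of $\bH$. It is finitely presented,
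residually finite, non-amenable and ICC, and $\beta_1^{(2)}(\Gamma)=0$ by \cite{Do}. Fix a
smooth triangulation of $\Gamma\backslash\bH$, order its vertices, and lift it to $\bH$.
Let $V,E,T$ be the sets of vertices, edges and triangles upstairs, each simplex being
listed in increasing order, and fix $o\in V$. The letter $C$ and the symbol $O(\cdot)$
refer to constants depending only on these data and on the auxiliary choices fixed in \S2.

We write $\delta$ for the simplicial coboundary. For a $1$-cochain $\xi$ put
$$
(\dv\xi)(x):=\sum_{(x,x')\in E}\xi(x,x')-\sum_{(x',x)\in E}\xi(x',x).
$$
On equivariant cochains, with sums taken over orbit representatives, $-\dv$ is the adjoint
of $\delta$.

A {\it connection} in a von Neumann algebra $\cA$ is a family of unitaries $U(e)\in\cA$,
$e\in E$. We set $U(x',x):=U(x,x')^*$ and $U(x,x):=1$. Its holonomy around
$\Delta=(x_0,x_1,x_2)\in T$ and its defect are
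$$
H(\Delta):=U(x_0,x_1)U(x_1,x_2)U(x_0,x_2)^*,\qquad
\df(U):=\sup_\Delta\|H(\Delta)-1\|.
$$
The connection is {\it flat} if $\df(U)=0$. In that case the product $U(x,x')$ along an
edge path depends only on its endpoints $x,x'\in V$. A unitary-valued $0$-cochain $G$ acts
by the gauge transformation $(G\cdot U)(x,x'):=G(x)U(x,x')G(x')^*$.

Let $\cH$ be the real Hilbert space of square integrable $1$-forms on $\bS$. Its norm is
conformally invariant, so $\Gamma$ acts on it orthogonally. On the algebraic tensor product
$\cH\odot\cA$ we use the $\cA$-valued inner product and the norm
$$
\<v\otimes q,v'\otimes q'\>:=\<v,v'\>\,qq'^*,\qquad\|\Phi\|:=\|\<\Phi,\Phi\>\|^{1/2},
$$
and we identify $v$ with $v\otimes1$. For $u\in C^\infty(\bS;\bR)\odot\cA$ we denote its
differential by $\nabla u\in\cH\odot\cA$ and put
$$
|u|:=\sup_{\theta\in\bS}\|u(\theta)\|+\|\nabla u\|.
$$

\section{Cochains and the sphere at infinity}

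We begin with the cocycle that will drive the deformation.

\begin{lemma}\label{L-2.1}
There are an equivariant $1$-cochain $\omega:E\to\cH$ and an equivariant family of real
linear functionals $\ell_x$, $x\in V$, on $C^\infty(\bS;\bR)$ such that $\omega\ne0$,
$\delta\omega=0$, $\dv\omega=0$, $\ell_x(1)=1$ and
\begin{equation}\label{F-2.1}
\<\nabla u,\omega(x,x')\>=\ell_{x'}(u)-\ell_x(u),\qquad\|\ell_x(u)\|\le C|u|
\end{equation}
for all $u\in C^\infty(\bS;\bR)\odot\cA$.
\end{lemma}

\begin{proof}
Let $\cH_0\subset\cH$ be the closure of the exact forms and $\nu_x$ the visual probability
measure at $x$. By the Poincar\'e inequality there is a unique $\omega_0(x,x')\in\cH_0$
with $\<\nabla u,\omega_0(x,x')\>=\nu_{x'}(u)-\nu_x(u)$ for scalar $u$. This is an
equivariant cocycle.

There is no almost invariant sequence of unit vectors $v_k\in\cH$. Indeed, the probability
measures $|v_k(\theta)|^2d\theta$ would accumulate at a $\Gamma$-invariant probability
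measure on $\bS$, and none exists. Thus $\delta$ has closed range on equivariant
$\cH_0$-valued $0$-cochains, and one of these, $f$, minimizes the norm of
$\omega:=\omega_0+\delta f$. Then $\dv\omega=0$. The cochain $f$ is bounded by
cocompactness, so $\ell_x(u):=\nu_x(u)+\<\nabla u,f(x)\>$ satisfies \eqref{F-2.1}.

If $\omega=0$, then $\omega_0(o,x)=f(o)-f(x)$ is bounded in $x$. Letting
$x\to\theta\in\bS$, we find that $u\mapsto u(\theta)-\nu_o(u)$ is bounded for the Dirichlet
norm. This is false in dimension two.
\end{proof}

The next lemma gives a bounded cocycle an approximate primitive depending on a point at
infinity. What matters is that the error is small in the Dirichlet norm.

\begin{lemma}\label{L-2.2}
For each $R\ge1$ there is an equivariant family $k_R(e,\Delta)\in C^\infty(\bS;\bR)$,
$e\in E$, $\Delta\in T$, vanishing when $\dist(e,\Delta)>R+C$, with the following property.
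For a bounded $2$-cochain $F:T\to\cA$ put $(K_RF)(e):=\sum_\Delta k_R(e,\Delta)F(\Delta)$.
Then
\begin{itemize}
\item[(i)] $|(K_RF)(e)|\le CR\|F\|_\infty$;
\item[(ii)] if $\delta F=0$, then
$|(\delta K_RF)(\Delta)-F(\Delta)|\le CR^{-1/2}\|F\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Whitney's construction, with a smooth partition of unity subordinate to the open stars,
is a local equivariant cochain map from simplicial cochains to smooth forms, and it is a
right inverse of integration over simplices \cite[\S6.2]{ST}. Let $f$ be the $\cA$-valued
$2$-form corresponding to $F$. It is bounded by $C\|F\|_\infty$ together with its first two
covariant derivatives.

Let $\mathbf n_\theta$ be the unit vector field on $\bH$ pointing to $\theta\in\bS$, and
$\ffi_r^\theta$ its flow. We claim that, over a fixed compact subset of $\bH$ and for a
fixed round metric on $\bS$,
\begin{equation}\label{F-2.2}
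\big\|\nabla_\theta^{\,p}\,(\ffi_r^\theta)^*f\big\|\le Ce^{(p-1)r}\|F\|_\infty,
\qquad p=0,1,2,\quad r\ge0.
\end{equation}
Identify the oriented frame bundle of $\bH$ with $\mathrm{PSL}_2(\bC)$, so that the frame
flow is right multiplication by a diagonal subgroup $(\mathbf a_r)$, and let $f_{kl}$ be
the components of $f$. If the first vector of a frame $g$ points to $\theta$, the
differential of $\ffi_r^\theta$ sends $g$ to $g\mathbf a_r$ with its three vectors scaled
by $1,e^{-r},e^{-r}$. So the components of $(\ffi_r^\theta)^*f$ in the frame $g$ are
$e^{-r}f_{12}(g\mathbf a_r)$, $e^{-r}f_{13}(g\mathbf a_r)$ and
$e^{-2r}f_{23}(g\mathbf a_r)$. Each left invariant derivative in $g$ costs at most
$\|\mathrm{Ad}\,\mathbf a_{-r}\|\le Ce^r$. Locally $g$ can be chosen to depend smoothly on
the base point and on $\theta$, and \eqref{F-2.2} follows.

Define
$$
(K_RF)(e)(\theta):=-\int_0^R\Bigl(1-\frac rR\Bigr)
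\int_e\iota_{\mathbf n_\theta}(\ffi_r^\theta)^*f\,dr.
$$
This has the required form. By equivariance it suffices to prove the estimates for finitely
many $e$ and $\Delta$, and (i) follows from \eqref{F-2.2}. If $\delta F=0$, then $f$ is
closed. Cartan's formula, Stokes' theorem and an integration by parts in $r$ give
$$
(\delta K_RF)(\Delta)-F(\Delta)=-\frac1R\int_0^Ru_r\,dr,\qquad
u_r(\theta):=\int_\Delta(\ffi_r^\theta)^*f.
$$
The supremum norm of the right side is at most $CR^{-1}\|F\|_\infty$. For $r\le r'$,
integrate by parts on $\bS$ so that both derivatives fall on $u_r$. Then \eqref{F-2.2}
yields $\|\<\nabla u_r,\nabla u_{r'}\>\|\le Ce^{r-r'}\|F\|_\infty^2$. Taking adjoints for
$r>r'$, we get
$$
\Big\|\frac1R\int_0^R\nabla u_r\,dr\Big\|^2
\le\frac{C\|F\|_\infty^2}{R^2}\int_0^R\!\!\int_0^Re^{-|r-r'|}\,dr\,dr'
\le\frac{2C\|F\|_\infty^2}R,
$$
which proves (ii).
\end{proof}

Fix an equivariant family of smooth functions $\psi_y\ge0$, $y\in V$, with $\psi_y$
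supported in the open star of $y$ and $\sum_y\psi_y^2=1$. The following is the usual proof
that the boundary action is amenable.

\begin{lemma}\label{L-2.3}
For each $\eps>0$ there is an equivariant family of continuous functions
$\zeta_{x,y}\ge0$ on $\bS$, $x,y\in V$, vanishing when $\dist(x,y)$ is large, such that
$\sum_y\zeta_{x,y}^2=1$ and $\sum_y(\zeta_{x,y}-\zeta_{x',y})^2\le\eps^2$ for adjacent
$x,x'$.
\end{lemma}

\begin{proof}
Put $\zeta_{x,y}(\theta)^2:=L^{-1}\int_0^L\psi_y(\ffi_r^\theta x)^2\,dr$. After a bounded
shift of the parameter, the rays from $x$ and $x'$ to $\theta$ are at distance
$O(e^{-r})$. Hence
$\sum_y(\zeta_{x,y}-\zeta_{x',y})^2\le\sum_y|\zeta_{x,y}^2-\zeta_{x',y}^2|\le C/L$
pointwise, and we take $L$ large.
\end{proof}

Finally we need a radial gauge whose error does not grow with the distance. The proof uses
the standard passage to almost flat bundles (cf.\ \cite{CGM}).

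\begin{lemma}\label{L-2.4}
There is $\eps_*>0$ such that to each connection $U$ with $\df(U)\le\eps_*$ one can assign
unitaries $g(x,y)$, $x,y\in V$, in the $C^*$-algebra generated by $U$, with $g(x,x)=1$,
$g(y,x)=g(x,y)^*$ and
\begin{equation}\label{F-2.3}
\|U(x,x')g(x',y)-g(x,y)\|\le C\df(U)
\end{equation}
for all adjacent $x,x'$ and all $y$. The assignment commutes with translations by $\Gamma$
and with automorphisms of $\cA$. Each $g(x,y)$ is a norm-Lipschitz function of finitely
many $U(e)$.
\end{lemma}

\begin{proof}
For $z\in\bH$ consider the finitely supported self-adjoint matrix
$$
\Theta(z):=\bigl[\psi_x(z)U(x,x')\psi_{x'}(z)\bigr]_{x,x'\in V}.
$$
On a closed $3$-simplex with first vertex $x_0$, conjugate it by the constant diagonal
unitary with entries $U(x_0,x)$. It then differs by $O(\df(U))$ in the $C^1$-norm from the
real rank one projection $\Pi_0=[\psi_x\psi_{x'}]$. If $\eps_*$ is small, the same holds for
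the Riesz projection $\Pi(z)$ of $\Theta(z)$ near $1$. Since
$\Pi_0\,d\Pi_0\wedge d\Pi_0=0$, the unitary connection $\Pi\circ d$ on the range of $\Pi$
has curvature $O(\df(U))$.

The fiber at a vertex $x$ is the $x$-th copy of $\cA$. Along an edge $(x,x')$ the fiber is
generated by the parallel section with entries $\psi_x$ and $\psi_{x'}U(x',x)$, so the
transport from $x'$ to $x$ is $U(x,x')$. Let $g(x,y)$ be the transport from $y$ to $x$
along the geodesic. The holonomy around the boundary of a disk differs from $1$ by at most
the integral of the norm of the curvature. The geodesic cone from $y$ over an edge has
area at most the length of the edge, because $\cosh r-1\le\sinh r$. This gives
\eqref{F-2.3}. The remaining assertions follow from the resolvent formula for $\Pi$ and
the linear differential equation of parallel transport.
\end{proof}

\section{Construction of flat connections}

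Let $\cK$ be a separable infinite dimensional real Hilbert space, and let
$(\cN,\tau)\cong L\bF_\infty$ be generated by the semicircular system over
$L^2(\bR_+;\cK\oplus\cK)$, with its time filtration $(\cN_t)$. It contains circular
Brownian motions $Z_t(k)$, real linear in $k\in\cK$. We use the free stochastic calculus of
\cite{BS}, whose It\^o rules for adapted $q$ are
$$
dZ(k)\,q\,dZ(k')^*=dZ(k)^*\,q\,dZ(k')=\<k,k'\>\tau(q)\,dt,\qquad dZ(k)\,q\,dZ(k')=0.
$$
An orthogonal operator $Q$ on $\cK$ induces the automorphism
$\sigma_Q:Z_t(k)\mapsto Z_t(Qk)$ of $\cN$.

Given a sequence $\rho=(\rho_m)_{m\ge0}$ of positive numbers, call a family
$j=(j_{m,y})_{m\ge0,\,y\in V}$ of isometries $\cH\to\cK$ {\it admissible} if $j_{m,y}$ and
$j_{m,y'}$ have orthogonal ranges whenever $0<\dist(y,y')\le\rho_m$. The group $\Gamma$ acts
on such families by $(\gamma j)_{m,\gamma y}:=j_{m,y}\circ\gamma^{-1}$. This section is
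devoted to the next theorem.

\begin{thm}\label{T-3.1}
For every sufficiently small $a>0$ there is a sequence $\rho$ such that each admissible
$j$ determines a flat connection $U=U^j$ and a self-adjoint $1$-cochain $\xi=\xi^j$ in
$\cN$ with the following properties, the constants being independent of $a$ and $j$.
\begin{itemize}
\item[(1)] $\|\xi(e)\|\le Ca$, $\|U(e)-1-i\xi(e)\|\le Ca^2$ and $\|\dv\xi(x)\|\le Ca^2$.
\item[(2)] $\tau(\xi(e))=0$ and $\|\xi(e)\|_2\ge a\|\omega(e)\|$.
\item[(3)] $U^{\gamma j}(\gamma e)=U^j(e)$ and $U^{Qj}(e)=\sigma_Q(U^j(e))$. If each
$j_{m,y}$ is a countably valued measurable function of a parameter, then $U^j(e)$ is
measurable. The same statements hold for $\xi$.
\item[(4)] For admissible $j,j'$ we have
$|\tau(\xi^j(e)\xi^{j'}(e))|\le Ca^2\sum_m\exp(-m/16)$. The sum is over those $m$ for which
the ranges of $j_{m,y}$ and $j'_{m,y'}$ are non-orthogonal for some $y,y'$ within distance
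$\rho_m$ of $e$.
\end{itemize}
\end{thm}

We will obtain $U$ as the limit of a diffusion of connections that starts at $U=1$ and
whose defect decays exponentially. First we need a norm estimate for stochastic integrals.
Let $dM$ be a finite sum of terms $p\,dZ(k)\,p'$ and $p\,dZ(k)^*p'$ with adapted,
piecewise norm-continuous coefficients. Let $\sn{dM}$ be the least $\kappa\ge0$ such that,
at the time in question,
$$
dM\,q\,dM^*\le\kappa^2\tau(q)\,dt\quad\text{and}\quad
dM^*q\,dM\le\kappa^2\tau(q)\,dt\qquad\text{for all }q\ge0.
$$
By the Cauchy--Schwarz inequality this is a $*$-invariant seminorm, and
$$
\sn{p\,dM\,p'}\le\|p\|\,\|p'\|\,\sn{dM},\qquad\|dM\,dM'\|\le\sn{dM}\,\sn{dM'}\,dt.
$$
The following is a variant of the operator norm inequality of Biane and Speicher
\cite{BS}.

\begin{lemma}\label{L-3.2}
$\big\|\int_0^tdM\big\|\le6\bigl(\int_0^t\sn{dM_s}^2\,ds\bigr)^{1/2}$.
\end{lemma}

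\begin{proof}
It suffices to obtain the constant $2\sqrt2$ when $M_t=\int_0^tdM$ is self-adjoint. Put
$\mu_k:=\tau((M_t^2)^{k/2})$. By It\^o's formula,
$$
d\mu_{2p}=p\sum_{k+l=2p-2}\tau(M^k\,dM\,M^l\,dM)
\le p\,\sn{dM}^2\sum_{k+l=2p-2}\mu_k\mu_l\,dt.
$$
We have $2\mu_{2k+1}\mu_{2l-1}\le\mu_{2k}\mu_{2l}+\mu_{2k+2}\mu_{2l-2}$, so the last sum is
at most $2\sum_{k+l=p-1}\mu_{2k}\mu_{2l}$. By induction on $p$, $\mu_{2p}$ is at most the
$2p$-th moment of the semicircle law of variance $2\int_0^t\sn{dM_s}^2ds$. Now let
$p\to\infty$.
\end{proof}

On the time interval $[m,m+1)$ we use the parameters
$$
\alpha:=a\exp(-m/32),\qquad\eps:=\alpha^{16},\qquad R:=\alpha^{-4},
$$
and the functions $\zeta_{x,y}$ of Lemma \ref{L-2.3} for this $\eps$. Choose $\rho_m$ so
large that $\zeta_{x',y}=0$ whenever $x'$ is equal or adjacent to $x$ and
$\dist(x,y)>\rho_m/2$.

Let $U$ be a connection in $\cN_t$ of small defect, and let $g$ be as in Lemma
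\ref{L-2.4}. For $x\in V$ and $\Phi=\sum_kv_k\otimes\Phi_k\in\cH\odot\cN_t$ define the
self-adjoint differential
$$
D_x(\Phi):=\sum_{y,k}\Phi_k\,g(x,y)\,dZ_t\bigl(j_{m,y}(\zeta_{x,y}v_k)\bigr)\,g(x,y)^*
+(\text{its adjoint}).
$$
It is real linear in $\Phi$.

\begin{lemma}\label{L-3.3}
Assume $\df(U)\le\eps$. Then
\begin{itemize}
\item[(i)] $\sn{D_x(\Phi)}\le2\|\Phi\|$;
\item[(ii)] $\sn{uD_{x'}(\Phi)u^*-D_x(u\Phi u^*)}\le C\eps\|\Phi\|$ if $x,x'$ are adjacent
and $u=U(x,x')$;
\item[(iii)] $D_x(\Phi)D_x(\Phi')=\bigl(\<\Phi,\Phi'\>+\tau(\<\Phi',\Phi\>)\bigr)dt$.
\end{itemize}
\end{lemma}

\begin{proof}
The ranges of the isometries $j_{m,y}$ that occur are mutually orthogonal. So (iii) follows
from the It\^o rules and $\sum_y\zeta_{x,y}^2=1$. More generally, let
$$
dM=\sum_{y,k}\Phi_k\,p_y\,dZ\bigl(j_{m,y}(\chi_yv_k)\bigr)\,p'_y,
$$
where the $\chi_y$ are real functions with $\sum_y\chi_y^2\le\kappa_1^2$, and
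$\|p_y\|\,\|p'_y\|\le\kappa_2$. With
$P:=\sum_y\<\chi_y\Phi,\chi_y\Phi\>\le\kappa_1^2\|\Phi\|^2$, the It\^o rules give, for
$q\ge0$,
$$
dM\,q\,dM^*\le\kappa_2^2\tau(q)P\,dt,\qquad dM^*q\,dM\le\kappa_2^2\tau(qP)\,dt.
$$
Thus $\sn{dM}\le\kappa_1\kappa_2\|\Phi\|$, which proves (i). For (ii), replace
$\zeta_{x',y}$ by $\zeta_{x,y}$, and then each of the two occurrences of $ug(x',y)$ by
$g(x,y)$. Lemma \ref{L-2.3} and \eqref{F-2.3} bound the three errors.
\end{proof}

Put $F(\Delta):=\im H(\Delta)$, and for $x\in V$ put
$F^x(\Delta):=g(x,z)F(\Delta)g(x,z)^*$, where $z$ is the first vertex of $\Delta$. Write
$q^\circ:=q-\tau(q)$. For $e=(x,x')\in E$ define
\begin{align*}
b(e)&:=(K_RF^x)(e),\\
\Phi(e)&:=\alpha\,\omega(e)+\frac i{2\alpha}\nabla b(e),\\
B(e)&:=-\frac12\bigl((\ell_x+\ell_{x'})(b(e))\bigr)^\circ.
\end{align*}
Both $b(e)$ and $B(e)$ are self-adjoint. For a $1$-cochain $c$ and
$\Delta=(x_0,x_1,x_2)$ write
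$$
\delta_Uc(\Delta):=c(x_0,x_1)+U(x_0,x_1)\,c(x_1,x_2)\,U(x_0,x_1)^*-c(x_0,x_2).
$$

\begin{lemma}\label{L-3.4}
If $\df(U)\le\eps$, then $|b(e)|\le C\alpha^{12}$ and
$|\delta_Ub(\Delta)-F(\Delta)|\le C\alpha^2\eps$. Consequently
$\|\Phi(e)\|\le C\alpha$, $\|B(e)\|\le C\alpha^{12}$ and
$\|\delta_U\Phi(\Delta)\|\le C\alpha\eps$.
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{L-2.2}\,(i). Let $\Delta=(x_0,x_1,x_2)$. By \eqref{F-2.3},
the unitaries $g(x_0,z)U(z,z')g(z',x_0)$ are $1+O(\eps)$ uniformly in $(z,z')\in E$. If
$A(z,z')$ denotes their imaginary part, they equal $1+iA(z,z')+O(\eps^2)$, and so
$F^{x_0}=\delta A+O(\eps^2)$ uniformly on $T$. Again by \eqref{F-2.3},
$$
U(x_0,x_1)F^{x_1}U(x_0,x_1)^*=F^{x_0}+O(\eps^2)
$$
uniformly on $T$. Lemma \ref{L-2.2} now gives, in the norm $|\cdot|$,
$$
\delta_Ub(\Delta)=(\delta K_R\delta A)(\Delta)+O(R\eps^2)
=F(\Delta)+O(R^{-1/2}\eps+R\eps^2).
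$$
This is the second bound. The others follow from \eqref{F-2.1}, from $\delta\omega=0$, and
from the fact that $F(\Delta)$ is constant on $\bS$.
\end{proof}

Consider the system
\begin{equation}\label{F-3.1}
dU_t(e)=\Bigl(i\,d\beta(e)-\frac12\,d\beta(e)^2+iB(e)\,dt\Bigr)U_t(e),\qquad U_0(e)=1,
\end{equation}
where $d\beta(e):=D_x(\Phi(e))$ for $e=(x,x')$ and all coefficients are computed from
$U_t$. The next lemma explains the choice of $\Phi$ and $B$.

\begin{lemma}\label{L-3.5}
Let $U_t$ be a unitary solution of \eqref{F-3.1} on an initial time interval, throughout
which $\df(U_t)\le\eps$. Then each holonomy $H=H_t(\Delta)$ satisfies
\begin{equation}\label{F-3.2}
dH=-(H-1)\,dt+O(\alpha^2\eps)\,dt+dM,\qquad\sn{dM}\le C\alpha\eps.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta=(x_0,x_1,x_2)$ and $u=U(x_0,x_1)$. Put
$$
d\beta_1:=d\beta(x_0,x_1),\qquad d\beta_2:=u\,d\beta(x_1,x_2)u^*,\qquad
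d\beta_3:=H\,d\beta(x_0,x_2)H^*,
$$
define $B_1,B_2,B_3$ likewise, and let $d\eta:=d\beta_1+d\beta_2-d\beta_3$. The product
rule gives
\begin{equation}\label{F-3.3}
dH\,H^*=i\,d\eta-\frac12d\eta^2+\frac12[d\eta,d\beta_3]-\frac12[d\beta_1,d\beta_2]
+i(B_1+B_2-B_3)\,dt.
\end{equation}
The commutators and the $B_k$ have trace zero. Hence It\^o's formula, applied to the
logarithmic series, yields
$$
d\,\tau(\log H)=\tau(dH\,H^*)-\frac12\tau\bigl((dH\,H^*)^2\bigr)=0.
$$
So $\tau(\log H)=0$ at all times, and $F=F(\Delta)$ has trace $O(\eps^2)$.

By Lemmas \ref{L-3.3} and \ref{L-3.4}, $d\eta$ differs from
$D_{x_0}(\delta_U\Phi(\Delta))$ by $O(\alpha\eps)$ in $\sn{\cdot}$, whence
$\sn{d\eta}\le C\alpha\eps$. Thus $dM:=i\,d\eta\,H$ satisfies the stated bound, and the
second and third terms in \eqref{F-3.3} are $O(\alpha^2\eps)\,dt$.

To compute the fourth term, put $\Phi_1:=\Phi(x_0,x_1)$ and $\Phi_2:=u\Phi(x_1,x_2)u^*$,
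define $b_1,b_2$ likewise, and write $\ell_k:=\ell_{x_k}$. By Lemma \ref{L-3.3},
$$
[d\beta_1,d\beta_2]=\bigl(J^\circ+O(\alpha^2\eps)\bigr)dt,\qquad
J:=\<\Phi_1,\Phi_2\>-\<\Phi_2,\Phi_1\>.
$$
In $J$ the terms quadratic in $\omega$ cancel, and those quadratic in $b$ are
$O(\alpha^{22})$. So \eqref{F-2.1} gives
$$
J=-i\bigl((\ell_1-\ell_0)(b_2)-(\ell_2-\ell_1)(b_1)\bigr)+O(\alpha^{22}).
$$
With $\tilde B(x,x'):=(\ell_x+\ell_{x'})(b(x,x'))$ we have the identity
$$
(\ell_1-\ell_0)(b_2)-(\ell_2-\ell_1)(b_1)
=\delta_U\tilde B(\Delta)-(\ell_0+\ell_2)(\delta_Ub(\Delta)).
$$
By Lemma \ref{L-3.4} and $\ell_k(1)=1$, its right side is
$\delta_U\tilde B(\Delta)-2F+O(\alpha^2\eps)$. Since $B=-\tilde B^\circ/2$, we obtain
$$
-\frac12[d\beta_1,d\beta_2]
=\bigl(-i\,\delta_UB(\Delta)-iF^\circ+O(\alpha^2\eps)\bigr)dt.
$$
The term $-i\,\delta_UB(\Delta)$ cancels the last term of \eqref{F-3.3} up to
$O(\alpha^{12}\eps)$. Finally $iF^\circ H=H-1+O(\eps^2)$, and \eqref{F-3.2} follows.
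\end{proof}

\begin{proof}[Proof of Theorem \ref{T-3.1}]
Extend the coefficients of \eqref{F-3.1} to families that are uniformly close to a
connection of small defect, by evaluating them at the unitary parts of the polar
decompositions. For fixed $m$ they are sums of boundedly many terms, each a bounded
Lipschitz function of boundedly many $U(e)$, uniformly over $E$. By Lemma \ref{L-3.2},
Picard iteration in the norm $\sup_{t,e}\|\cdot\|$ gives a unique solution starting from
any connection of defect at most $\eps$, on a time interval whose length depends only on
$a$ and $m$. It is norm-continuous uniformly in $e$. It remains unitary, since
$d(U(e)^*U(e))=0$ and $\cN$ is finite.

Note that $\eps$ lies between $a^{16}e^{-t/2}$ and $2a^{16}e^{-t/2}$. As long as
$\df(U_t)\le\eps$, we may integrate \eqref{F-3.2} and apply Lemma \ref{L-3.2} to get
$$
e^t\df(U_t)\le Ca^{17}\int_0^te^{s/2}\,ds+Ca^{17}\Bigl(\int_0^te^{s}\,ds\Bigr)^{1/2}.
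$$
So $\df(U_t)\le3Ca^{17}e^{-t/2}$, which is at most $\eps/4$ when $a$ is small. By
continuity the solution exists for all $t$ and obeys this bound.

Since $\int_0^\infty\alpha^2dt\le Ca^2$, Lemma \ref{L-3.2} shows that
$\|U_t(e)-1\|\le Ca$ and that $U_t(e)$ converges in norm as $t\to\infty$. The limit $U$ is
flat. For $e=(x,x')$ put
$$
\xi(e):=\int_0^\infty\alpha\,D_x(\omega(e)).
$$
Then $\|\xi(e)\|\le Ca$. The drift in \eqref{F-3.1} is $O(\alpha^2)$, and
$$
\sn{d\beta(e)U_t(e)-\alpha D_x(\omega(e))}\le Ca\alpha,
$$
so $U(e)=1+i\xi(e)+O(a^2)$. For adjacent $x,x'$ and $v\in\cH$, Lemma \ref{L-3.3}\,(ii) and
the bound on $U_t-1$ give $\sn{D_{x'}(v)-D_x(v)}\le Ca\|v\|$. Together with $\dv\omega=0$,
this shows that $\|\dv\xi(x)\|\le Ca^2$. Thus (1) holds.

Stochastic integrals have trace zero, and Lemma \ref{L-3.3}\,(iii) gives
$\|\xi(e)\|_2^2=2\|\omega(e)\|^2\int_0^\infty\alpha^2dt$, whence (2). The identities in (3)
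follow from uniqueness. Measurability passes through the Picard iteration, as each iterate
at an edge depends on finitely many $j_{m,y}$ and continuously on finitely many initial
values. For (4), apply the It\^o isometry: the interval $[m,m+1)$ contributes
$O(\alpha^2)$, and it contributes nothing if the relevant ranges are orthogonal.
\end{proof}

\section{Entropy and non-isomorphism}

We can now state the main result.

\begin{thm}\label{T-4.1}
Let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold.
\begin{itemize}
\item[(1)] There is $c>0$ such that
$$
c\,[\Gamma:\Lambda]\le h(L\Lambda)<\infty
$$
for every finite index subgroup $\Lambda$ of $\Gamma$.
\item[(2)] The fundamental group of $L\Gamma$ is $\{1\}$.
\item[(3)] Any {\rm II}$_1$ factor is isomorphic to $L\Lambda$ for at most finitely many
finite index subgroups $\Lambda$ of $\Gamma$. In particular, these subgroups give
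infinitely many non-isomorphic factors.
\end{itemize}
\end{thm}

\begin{proof}
The finiteness in (1) is Proposition \ref{P-1.1}\,(iii), and the lower bound is proved in
\S5.2. Given (1), assertion (2) follows from Proposition \ref{P-1.1}\,(ii). For (3), the
isomorphism class of $L\Lambda$ bounds $[\Gamma:\Lambda]$ by (1). The group $\Gamma$ has
finitely many subgroups of each index, and it has subgroups of arbitrarily large finite
index by residual finiteness.
\end{proof}

Since $h$ counts microstates only up to conjugation, we have to know that $\xi$ cannot be
changed much by a gauge transformation close to $1$. Let $n=[\Gamma:\Lambda]$, and let
$\Lambda$ act on a tracial von Neumann algebra $(\cA,\tau)$ preserving the trace. For a
$\Lambda$-equivariant cochain $c$ and $p=1,2$ put
$$
\|c\|_p:=\Bigl(\frac1n\sum_s\|c(s)\|_p^p\Bigr)^{1/p},
$$
where $s$ runs over representatives of the $\Lambda$-orbits of simplices of the relevant
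dimension. With this normalization no constant below depends on $\Lambda$.

\begin{lemma}\label{L-4.2}
Let $(U,\xi)$ and $(U',\xi')$ be equivariant pairs, each consisting of a connection and a
self-adjoint $1$-cochain in $\cA$, and both satisfying
\begin{equation}\label{F-4.1}
\|U-1\|_\infty+\|\xi\|_\infty=O(a),\qquad\|U-1-i\xi\|_2+\|\dv\xi\|_2=O(a^2).
\end{equation}
If an equivariant gauge transformation $G$ satisfies $\|G-1\|_2=O(a)$ and
$\|U-G\cdot U'\|_2=O(a^2)$, then $\|\xi-\xi'\|_2^2=O(a^3)$.
\end{lemma}

\begin{proof}
Expand $G(x)U'(x,x')G(x')^*$ around $1$ and use $G^*-1=-(G-1)-(G-1)^*(G-1)$. By the
Cauchy--Schwarz inequality, $\|G\cdot U'-U'+\delta G\|_1=O(a^2)$. Hence
$i(\xi-\xi')=-\delta(G-1)+r$ with $\|r\|_1=O(a^2)$. Pairing with $\xi-\xi'$ gives
$$
\|\xi-\xi'\|_2^2\le\|G-1\|_2\|\dv(\xi-\xi')\|_2+\|r\|_1\|\xi-\xi'\|_\infty=O(a^3),
$$
as claimed.
\end{proof}

\section{Random microstates and transportation cost}

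We first turn the connection of \S3 into random microstates of $L\Lambda$, and then bound
the probability of a neighborhood of one unitary orbit.

\subsection{A random matrix model}
Apply Theorem \ref{T-3.1} with $\cK=\ell^2(V)\otimes\cH$ and $j_{m,y}v=1_{\{y\}}\otimes v$.
The diagonal action of $\Gamma$ on $\cK$ is a multiple of the regular representation. So
$\cN$ is generated by a free semicircular family $s=(s_{\gamma,k})_{\gamma\in\Gamma,k\in\bN}$
on which the induced action is $\sigma_\gamma(s_{\gamma',k})=s_{\gamma\gamma',k}$. By
Theorem \ref{T-3.1}\,(3), $U$ and $\xi$ are equivariant.

Let $[\Gamma:\Lambda]=n$, and let $u_\lambda$ be the canonical unitaries of
$\cN\rtimes\Lambda$. By flatness, $\lambda\mapsto U(o,\lambda o)u_\lambda$ is a
homomorphism. Its trace vanishes off the identity, so its image generates a copy of
$L\Lambda$. Lift a spanning tree of the $1$-skeleton of $\Lambda\backslash\bH$ to a tree
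$\cT$ containing $o$. The edges $e=(x,\lambda x')\in E$ with $x,x'\in\cT$ and
$\lambda\in\Lambda$ represent the $\Lambda$-orbits in $E$, and the $\lambda$ that occur
generate $\Lambda$. Thus our copy of $L\Lambda$ is generated by
\begin{equation}\label{F-5.1}
w_e:=U_\cT(o,x)\,U(e)\,u_\lambda\,U_\cT(x',o),
\end{equation}
where $U_\cT$ denotes the product along the path in $\cT$. We compute $h(L\Lambda)$ with
this tuple.

By residual finiteness there are representations $\pi_N:\Lambda\to\mathrm U(N)$, along a
sequence $N\to\infty$, with $\tr\,\pi_N(\lambda)\to0$ for $\lambda\ne1$. Let $\Lambda$ act
on $M_N(\bC)$ by $\mathrm{Ad}\,\pi_N$. Let $X=(X_{\gamma,k})$ be independent normalized GUE
matrices, where $\gamma$ runs over a transversal of $\Lambda\backslash\Gamma$, and put
$X_{\lambda\gamma,k}:=\pi_N(\lambda)X_{\gamma,k}\pi_N(\lambda)^*$. Only finitely many $k$
will be used at a time. We write
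$\|X-X'\|^2:=\sum\|X_{\gamma,k}-X'_{\gamma,k}\|_2^2$, summed over these $k$ and the
transversal.

\begin{lemma}\label{L-5.1}
There is $c_0>0$ such that the following holds for small $a$, with some $L=L(a)>0$
independent of $\Lambda$ and $N$. There is an equivariant self-adjoint $1$-cochain
$\Xi(X)$ in $M_N(\bC)$ such that:
\begin{itemize}
\item[(i)] $\|\Xi(X)-\Xi(X')\|_2\le Ln^{-1/2}\|X-X'\|$;
\item[(ii)] $\liminf_N\bE\|\Xi(X)-\Xi(X')\|_2^2\ge c_0^2a^2$ for independent $X,X'$;
\item[(iii)] for each neighborhood $\cO$ of the distribution of $(w_e)$ there is an
equivariant connection $U_X$ in $M_N(\bC)$, continuous in $X$, such that with probability
tending to $1$ the pair $(U_X,\Xi(X))$ satisfies \eqref{F-4.1}, and the tuple $W(X)$ given
by \eqref{F-5.1} with $U_X,\pi_N(\lambda)$ in place of $U,u_\lambda$ is an
$\cO$-microstate.
\end{itemize}
\end{lemma}

\begin{proof}
In $\cN\rtimes\Lambda$, the $s_{\gamma,k}$ with $\gamma$ in the transversal are free from
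the $u_\lambda$. By Voiculescu's asymptotic freeness theorem (\cite{Vo},
\cite[\S5.4]{AGZ}), $(\pi_N,X)$ converges in $*$-moments, in probability, to $(u,s)$.
Likewise $(X,X')$ converges to two free copies of $s$.

Let $\phi_r(t):=\max\{-r,\min\{t,r\}\}$. Its functional calculus is $1$-Lipschitz for
$\|\cdot\|_2$. For $e$ in a set of $\Gamma$-orbit representatives choose a self-adjoint
polynomial $p_e$ with $\|p_e(s)-\xi(e)\|_2\le a^2$, and define $p_{\gamma e}$ by translating
the variables. Put
$$
\Xi(X)(e):=\phi_{Ca}\bigl(p_e(\phi_2(X))\bigr),
$$
with $C$ as in Theorem \ref{T-3.1}\,(1). Right multiplication by a fixed element permutes
$\Lambda\backslash\Gamma$, so each $X_{\gamma,k}$ enters only boundedly many terms of the
norm $\|\cdot\|_2$. This gives (i). The limit $\phi_{Ca}(p_e(s))$ of $\Xi(X)(e)$ is within
$a^2$ of $\xi(e)$ in $\|\cdot\|_2$. Hence (ii) follows from freeness, Theorem
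\ref{T-3.1}\,(2) and $\omega\ne0$.

For (iii), write $U(e)=\exp(iA(e))$ with $A(e)$ self-adjoint of norm $O(a)$. Approximate
$A(e)$ by truncated polynomials in the same way, to a precision depending on $\cO$, and
exponentiate. The assertion follows from Theorem \ref{T-3.1}\,(1) and the convergence in
moments.
\end{proof}

\subsection{The lower bound for the entropy}
The law $\bP$ of $X$ is Gaussian with covariance $N^{-2}$ times the identity for the norm
$\|\cdot\|$. Talagrand's transportation cost inequality \cite{Ta} bounds the squared
Wasserstein distance from a probability measure to $\bP$ by $2N^{-2}$ times its relative
entropy. As in \cite[\S5.2]{HU}, we apply it to conditioned measures, for which it reads
\begin{equation}\label{F-5.2}
W_2\bigl(\bP(\,\cdot\,|\,\cG),\bP\bigr)^2\le\frac2{N^2}\log\frac1{\bP(\cG)}.
\end{equation}

\begin{lemma}\label{L-5.2}
For each $\cO$ and all large $N$ there is an event $\cG$ with
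$$
\bP(\cG)\ge e^{-o(N^2)}\,\Cov_{a^2}(\cO,N)^{-1}
$$
such that $\|\Xi(X)-\Xi(X')\|_2\le Ca^{3/2}$ for all $X,X'\in\cG$.
\end{lemma}

\begin{proof}
By Lemma \ref{L-5.1}\,(iii) and the pigeonhole principle, there is an event $\cG_0$ of
probability at least $(2\Cov_{a^2}(\cO,N))^{-1}$ on which \eqref{F-4.1} holds and $W(X)$
is within $a^2$ of one fixed unitary orbit. Fix $X_0\in\cG_0$. For $X\in\cG_0$ choose a
unitary $v$ with $\|W_e(X)-vW_e(X_0)v^*\|_2\le2a^2$ for all $e$. Put
$G_X(x):=(U_X)_\cT(x,o)\,v\,(U_{X_0})_\cT(o,x)$ for $x\in\cT$, and extend it equivariantly.
By \eqref{F-5.1},
\begin{equation}\label{F-5.3}
\|U_X-G_X\cdot U_{X_0}\|_2\le Ca^2.
\end{equation}
Both connections are $1+O(a)$, so $\|\delta G_X\|_2\le Ca$.

Since $\Gamma$ is non-amenable, the spectrum of the graph Laplacian $\delta^*\delta$ on
$\ell^2(V)$ lies in $[2\kappa,\infty)$ for some $\kappa>0$. On equivariant
$M_N(\bC)$-valued $0$-cochains, the trace of $(\delta^*\delta)^p$ equals
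$$
N^2\sum_{x\in\cT}\sum_{\lambda\in\Lambda}(\delta^*\delta)^p(x,\lambda x)\,
|\tr\,\pi_N(\lambda)|^2.
$$
After division by $N^2$, only $\lambda=1$ survives in the limit. So the eigenvectors with
eigenvalue less than $\kappa$ span a subspace of dimension $o(N^2)$. Every $G_X$ is within
$O(a)$ of a fixed bounded ball in this subspace, and that ball is covered by $e^{o(N^2)}$
balls of radius $a$.

Hence there is a closed ball of radius $O(a)$ such that the set $\cG$ of those
$X\in\cG_0$ for which \eqref{F-5.3} has a unitary solution $G_X$ in this ball has the
required probability. The set $\cG$ is Borel by compactness. For $X,X'\in\cG$, Lemma
\ref{L-4.2} applies with $G=G_XG_{X'}^*$ and gives the asserted bound.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T-4.1}\,{\rm(1)}]
Take two independent copies of an optimal coupling of $\bP$ and $\bP(\,\cdot\,|\,\cG)$. By
Lemma \ref{L-5.1}\,(i), Lemma \ref{L-5.2} and \eqref{F-5.2}, independent $X,X'$ of law $\bP$
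satisfy
$$
\bigl(\bE\|\Xi(X)-\Xi(X')\|_2^2\bigr)^{1/2}
\le Ca^{3/2}+\frac{2L}{\sqrt n}
\Bigl(\frac2{N^2}\log\Cov_{a^2}(\cO,N)+o(1)\Bigr)^{1/2}.
$$
Fix $a$, independently of $\Lambda$, so small that $Ca^{3/2}\le c_0a/2$. Then Lemma
\ref{L-5.1}\,(ii) gives
$$
\limsup_{N\to\infty}\frac1{N^2}\log\Cov_{a^2}(\cO,N)\ge\frac{c_0^2a^2}{32L^2}\,n
$$
for every $\cO$. This is the desired bound, and the proof of Theorem \ref{T-4.1} is
complete.
\end{proof}

\section{Cocycles of Bernoulli actions}

A probability measure preserving action of $\Gamma$ on $(\Omega,\mu)$ is
$\Ufin$-{\it cocycle superrigid} if every measurable cocycle with values in a closed
subgroup of the unitary group of a separable II$_1$ factor is cohomologous to a
homomorphism. Theorem \ref{T-3.1} requires only nearby noises to be free. We may therefore
let a point of $\Omega$ decide which noise is used at each vertex.

\begin{thm}\label{T-6.1}
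Let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold, acting on a
Bernoulli space $(\Omega,\mu)=(\Omega_0,\mu_0)^\Gamma$ with non-trivial standard base.
There is a cocycle with values in the unitary group of $L\bF_\infty$ that is not
cohomologous to a homomorphism. Thus the action is not $\Ufin$-cocycle superrigid,
although $\Gamma$ is non-amenable and $\beta_1^{(2)}(\Gamma)=0$.
\end{thm}

\begin{proof}
Fix a small $a$, the corresponding sequence $\rho$, and a set $V_0$ of representatives of
$\Gamma\backslash V$. The action is essentially free. So for each $m$ there is a Borel map
$\kappa_m:\Omega\to\bN$ such that $\kappa_m(\gamma z)\ne\kappa_m(z)$ almost everywhere for
each of the finitely many $\gamma\ne1$ that move some point of $V_0$ by at most $\rho_m$.
Take $\cK=\ell^2(V_0\times\bN)\otimes\cH$ and define
$$
j^z_{m,\gamma y}v:=1_{\{(y,\kappa_m(\gamma^{-1}z))\}}\otimes\gamma^{-1}v,
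\qquad y\in V_0,\ \gamma\in\Gamma.
$$
For almost every $z$ this family is admissible, and $j^{\gamma z}=\gamma j^z$. Theorem
\ref{T-3.1} gives measurable families $U^z$ and $\xi^z$ with
$U^{\gamma z}(\gamma e)=U^z(e)$ and $\xi^{\gamma z}(\gamma e)=\xi^z(e)$.

As $\mu$ is non-atomic, we may refine $\kappa_m$ so that all its level sets are as small
as we wish. We can thus arrange that, for independent $z,z'$, each $m$ occurs in the sum
in Theorem \ref{T-3.1}\,(4) with probability at most $a^2$. Then
\begin{equation}\label{F-6.1}
\Big\|\int\xi^z(e)\,d\mu(z)\Big\|_2^2
=\iint\tau(\xi^z(e)\xi^{z'}(e))\,d\mu(z)\,d\mu(z')\le Ca^4.
\end{equation}

By flatness, $c(\gamma,z):=U^z(\gamma^{-1}o,o)$ is a cocycle. Suppose that
$c(\gamma,z)=f(\gamma z)\pi(\gamma)f(z)^*$ for a homomorphism $\pi$ and a measurable
unitary-valued map $f$. Put $G^z(x):=U^z(x,o)f(z)$. Then
$$
U^z(x,x')=G^z(x)G^z(x')^*,\qquad G^{\gamma z}(\gamma x)=G^z(x)\pi(\gamma)^*.
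$$
Let $\cA:=L^\infty(\Omega\times\Omega)\,\bar\otimes\,\cN$, with $\Gamma$ acting diagonally
on $\Omega\times\Omega$ and trivially on $\cN$. The gauge transformation
$G(x):=G^z(x)G^{z'}(x)^*$ in $\cA$ is equivariant and satisfies $U^z=G\cdot U^{z'}$. Hence
$\|\delta G\|_2=O(a)$.

The representation of $\Gamma$ on $L^2(\cA)\ominus L^2(\cN)$ is a multiple of the regular
one, so it has spectral gap. Therefore $G$ is within $O(a)$ in $\|\cdot\|_2$ of a constant
$v\in\cN$. Replacing $v$ by a suitable value of $G(o)$, we may take it unitary. Now apply
Lemma \ref{L-4.2}, with $\Lambda=\Gamma$, to the pairs $(U^z,\xi^z)$ and
$(vU^{z'}v^*,v\xi^{z'}v^*)$ and to the gauge transformation $Gv^*$. It gives
$$
\|\xi^z-v\xi^{z'}v^*\|_2^2\le Ca^3
$$
in the norm of cochains with values in $\cA$. By Theorem \ref{T-3.1}\,(2) and
\eqref{F-6.1}, the left side is at least $2a^2\max_e\|\omega(e)\|^2-Ca^4$. This is a
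contradiction when $a$ is small.
\end{proof}

\end{document}
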